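\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\newcommand*\RR{\mathbb{R}}
\newcommand*\NN{\mathbb{N}}
\newcommand*\FF{\mathbb{F}}
\newcommand*\EE{\mathbb{E}}
\newcommand*\PP{\mathbb{P}}
\newcommand*\g{\mathfrak{g}}
\newcommand*\cC{\mathcal{C}}
\newcommand*\cD{\mathcal{D}}
\newcommand*\cK{\mathcal{K}}
\newcommand*\cN{\mathcal{N}}
\newcommand*\cU{\mathcal{U}}
\newcommand*\fM{\mathfrak{M}}
\newcommand*\fm{\mathfrak{m}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Riesz transforms on Lie groups]{$L^p$-bounds for Riesz transforms on Lie groups depending only on the dimension}
\author{Claude}
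\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be any connected Lie group of dimension $n$, and $\Delta$ any left-invariant sub-Laplacian on $G$. We prove that the Riesz transform $\nabla\Delta^{-1/2}$ is bounded on $L^p(G)$ for all $p\in(1,\infty)$, with a bound that depends on $p$ and $n$ alone. The same holds on all homogeneous Riemannian manifolds, with no curvature assumption. The proof rests on two facts. Below the scale of the spectral gap, $G$ is uniformly doubling modulo its exponentially distorted directions; and along these directions the heat semigroup is better than Lipschitz in $L^p$.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a connected Lie group with Lie algebra $\g$, equipped with a right Haar measure. Given left-invariant vector fields $X_1,\dots,X_d$ on $G$, we set
\[
\nabla u=(X_1u,\dots,X_du),\qquad \Delta=-\sum_{j=1}^d X_j^2 .
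\]
The operator $\Delta$ is nonnegative and essentially self-adjoint on $C_c^\infty(G)$, and $\|\nabla u\|_2=\|\Delta^{1/2}u\|_2$. We are concerned with the behaviour on $L^p(G)$ of the Riesz transform $\nabla\Delta^{-1/2}$.

Martini and Plewa \cite{MP} proved its boundedness for all $p\in(1,\infty)$ for the natural sub-Laplacians on the solvable extensions $N\rtimes\RR$ of Carnot groups $N$. We show that one bound serves for all groups of a given dimension and all choices of the vector fields.

\begin{thm}\label{thm:main}
For all $n\geq1$ and $p\in(1,\infty)$ there is a constant $C_{n,p}$ such that, for every connected Lie group $G$ of dimension $n$ and all left-invariant vector fields $X_1,\dots,X_d$ on $G$,
\begin{equation}\label{eq:main}
C_{n,p}^{-1}\|\Delta^{1/2}u\|_p\leq\|\nabla u\|_p\leq C_{n,p}\|\Delta^{1/2}u\|_p,\qquad u\in C_c^\infty .
\end{equation}
\end{thm}

\begin{cor}\label{cor:hom}
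The inequalities \eqref{eq:main} hold for the Riemannian measure, gradient and Laplacian of every connected homogeneous Riemannian manifold of dimension $n$, with a constant depending only on $n$ and $p$.
\end{cor}

The dependence on $n$ cannot be removed: Mao, Wang and Zhang \cite{MWZ} showed that for $p>2$ no bound is valid for all Carnot groups. For $p\leq2$ the upper bound in \eqref{eq:main} holds with a universal constant, by the solution of the Coulhon--Duong conjecture due to Chen, Jiang, B.~Li and H.-Q.~Li \cite{CJLL}. We use their result, and our contribution is the range $p>2$.

In this range, boundedness with a constant depending on the data is classical in two cases: groups of polynomial growth \cite{Al}, and nonamenable groups, where the spectral gap makes the problem local \cite{Lo}. Amenable groups of exponential growth are not doubling and have no spectral gap. After \cite{GS,HS,MV}, the full range of $p$ was reached for distinguished operators on $ax+b$ groups \cite{Ma}, on $N\rtimes\RR$ \cite{MP} and on Damek--Ricci spaces \cite{LM}. These proofs use explicit formulas and operator-valued multiplier theorems.

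Uniformity in the vector fields is a further problem, which is nontrivial already for compact groups. Left-invariant metrics may degenerate at several unrelated scales, and have no common lower Ricci bound, so Bakry's theorem \cite{Ba} does not apply. Eldredge, Gordina and Saloff-Coste conjectured that the left-invariant metrics of a compact group are uniformly doubling, and proved uniform doubling for $\mathrm{SU}(2)$ and for nilpotent groups \cite{EGS1,EGS2}. Theorem \ref{thm:main} must cover such degenerations together with exponential growth, and also nonamenable groups with an arbitrarily small spectral gap.

Our approach is organised around convex sets $\cK_r\subseteq\g$, generated by the $\ad$-nilpotent elements $Y$ for which $\exp(tY)$ stays within distance $r\log_2(2+|t|)$ of the identity. They are a quantitative substitute for the exponential radical of a solvable group \cite{Os}, and make sense in simple groups too. We show that, below the scale of the spectral gap, balls of radius $r$ are uniformly doubling modulo $\exp\cK_{Cr}$ (Theorem \ref{thm:geom}). This provides analogues of the admissible sets of Hebisch and Steger \cite{HS}. We then show that
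\[
\|(e^{-\Delta}f)(\cdot\,y)-e^{-\Delta}f\|_p\lesssim r^{1+\delta}\|f\|_p,\qquad y\in\exp\cK_r,
\]
for some $\delta>0$ (Proposition \ref{prop:key}). As the exponent exceeds $1$, the errors made in averaging over $\exp\cK_r$ can be summed over all scales. A good-$\lambda$ argument modelled on that of Auscher, Coulhon, Duong and Hofmann \cite{ACDH} completes the proof.

The constants come from a compactness argument and are not explicit. We obtain no endpoint estimate at $p=\infty$.

\subsection*{Structure of the paper}
Section \ref{S:prel} states the geometric theorem and derives heat kernel bounds from it. Section \ref{S:riesz} reduces the Riesz transform bound to the regularity estimate above. That estimate, and then the main results, are proved in Section \ref{S:reg}. Section \ref{S:app} is an appendix containing the proof of the geometric theorem.

\subsection*{Notation}
Functions are real-valued. We write $|A|$ for the right Haar measure of $A$, $\fint_A$ for the average over $A$, and $\|\mu\|$ for the total variation of a measure. The constants $c,C>0$, and those implicit in $\lesssim$, depend only on $n$, on the exponents involved and on any subscripts. A number is \emph{small} if it lies below such a constant.

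\section{Preliminaries}\label{S:prel}

\subsection{Standing assumptions}
Except in Section \ref{ss:proofs}, we assume that
\begin{equation}\label{eq:standing}
G\text{ is simply connected},\quad X_1,\dots,X_n\text{ is a basis of }\g,\quad \lambda_0<1,
\end{equation}
where $\lambda_0$ is the bottom of the $L^2$-spectrum of $\Delta$. Let $|g|$ be the Riemannian distance of $g$ from the identity $e$, and $B_r=\{g:|g|\leq r\}$. Replacing the $X_j$ by $RX_j$ divides distances by $R$ and multiplies $\lambda_0$ by $R^2$.

The right translations $\pi(g)u(x)=u(xg)$ are isometries of $L^p(G)$, and $\|\pi(g)u-u\|_p\leq|g|\,\|\nabla u\|_p$. We put $\pi(\mu)=\int\pi(g)\,d\mu(g)$. The heat semigroup is $H_t=e^{-t\Delta}=\EE\,\pi(g_t)$, where $g_t$ is Brownian motion started at $e$, and the Poisson semigroup is $P_t=e^{-t\sqrt\Delta}$. On $L^p$, $1<p<\infty$, both are analytic and have bounded maximal operators, with constants depending only on $p$ \cite{St}.

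For $t\leq1$ the heat kernel has $L^2$-norm $O(t^{-n/4})$, and $\|\nabla H_t\|_{p\to p}=O(t^{-1/2})$, with constants depending on the data \cite{Ro}. We use this only to know that certain suprema are finite.

\subsection{Exponentially distorted directions}\label{ss:dist}
On the set of $Y\in\g$ such that $\ad Y$ has spectral radius at most $1$, the exponential map is a local diffeomorphism and is proper. Indeed, there $\ad Y=\log\Ad(\exp Y)$, and the connected centre of $G$ is a closed vector group. Hence
\[
\cU_r=\{Y\in\g:\ \ad Y\text{ is nilpotent},\ |\exp tY|\leq r\log_2(2+|t|)\text{ for all }t\in\RR\}
\]
is compact, and so is its convex hull $\cK_r$. Clearly
\begin{equation}\label{eq:K}
\Ad(g)\cK_r\subseteq\cK_{r+2|g|},\qquad 2^j\cK_r\subseteq\cK_{(j+1)r}\quad(j\geq0).
\end{equation}
Since $\operatorname{tr}\ad$ vanishes on $\cK_r$, left translations by $\exp\cK_r$ preserve the measure.

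A \emph{Lie body} is a compact convex symmetric set $\cC\subseteq\g$ with $[\cC,\cC]\subseteq\theta\cC$. It is the unit ball of a norm $\|\cdot\|_\cC$ on a subalgebra. We fix $\theta=\theta(n)$ so small that, on $100n^2\cC$, the Baker--Campbell--Hausdorff product differs from addition by at most $1/(100n)$ in the $C^1$-norm. Then $(\exp\cC)^2$ is covered by $C$ left translates of $\exp\cC$ by elements of the group it generates. Moreover, the image $\nu_\cC$ under $\exp$ of the probability density proportional to $(1-\|Y\|_\cC)_+$ is symmetric, and
\begin{equation}\label{eq:nu}
\|\delta_{\exp Y}*\nu_\cC-\nu_\cC\|\lesssim\|Y\|_\cC .
\end{equation}

The following result is proved in Section \ref{S:app}.

\begin{thm}\label{thm:geom}
There are $r_0>0$ and $\kappa\in\NN$, depending only on $n$, such that the following hold for $r\leq r_0$.
\begin{enumerate}
\item[(i)] If $\emptyset\neq S=[-1,1]S\subseteq\cK_r$, then there is a Lie body $\cC$ with $S\subseteq\cC\subseteq\cK_{\kappa r}$ and $\exp\cC\subseteq(\exp S)^\kappa$.
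\item[(ii)] There are $x_1,\dots,x_\kappa\in G$ with $B_{2r}\subseteq\bigcup_i\exp(\cK_{\kappa r})B_rx_i$.
\end{enumerate}
\end{thm}

Taking $S=\cU_r$ shows that $\exp\cK_r\subseteq B_{2\kappa r}$. For small $r$ we fix a Lie body $\cC_r$ with $\cK_{12\kappa r}\subseteq\cC_r\subseteq\cK_{12\kappa^2r}$, and set
\[
N_r=\exp\cC_r,\qquad E_r=\pi(\nu_{\cC_r}),\qquad F_r^j=N_rB_{jr},\qquad F_r=F_r^1 .
\]
If $b\in B_r$ and $s\leq10r$, then (ii) and \eqref{eq:K} give $N_rbB_{2s}\subseteq\bigcup_iN_r^2bB_sx_i$, whence
\begin{equation}\label{eq:doubling}
|N_rbB_{2s}|\lesssim|N_rbB_s| .
\end{equation}
So $F_r^1,\dots,F_r^6$ have comparable measures, and they lie in $B_{Cr}$. The $L^2$-normalised multiple $\phi_r$ of $(1-\operatorname{dist}(\cdot,F_r^5)/r)_+$ thus satisfies $\|\nabla\phi_r\|_2\lesssim1/r$.

\begin{rem}
If $G$ has polynomial growth, then $\lambda_0=0$, and $\cK_r=\{0\}$ by the properness noted above. Thus (ii) contains the uniform doubling conjectured in \cite{EGS1}.
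\end{rem}

\subsection{Heat kernels}
The functions $\phi_r$ force Brownian motion to be diffusive; cf.\ \cite{PZ}.

\begin{lm}\label{lm:diff}
For small $t$ and all $\lambda>0$, $\PP(\max_{s\leq t}|g_s|>\lambda\sqrt t)\lesssim e^{-c\lambda}$.
\end{lm}
\begin{proof}
The function $\langle\pi(g)\phi_r,\phi_r\rangle$ is at most $1$ and vanishes for $|g|>Cr$. So $\PP(|g_s|>Cr)\leq\langle(I-H_s)\phi_r,\phi_r\rangle\lesssim s/r^2$. With $r$ a large multiple of $\sqrt t$, Ottaviani's inequality gives $\PP(\max_{s\leq t}|g_s|\geq C'\sqrt t)\leq1/2$. We iterate by the strong Markov property.
\end{proof}

For $\Lambda\geq1$, let $\Phi_\Lambda$ be the even function obtained by smoothly truncating the Fourier transform of $e^{-\lambda^2}$ to $[-\Lambda,\Lambda]$. For all $M$,
\begin{equation}\label{eq:trunc}
|e^{-\lambda^2}-\Phi_\Lambda(\lambda)|\lesssim_M\Lambda^{-M}(1+\lambda^2)^{-M}.
\end{equation}

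\begin{prop}\label{prop:kernel}
There is $D=D(n)$ with the following property. Let $r$ be small, $\Lambda\geq1$ and $t=r^2/\Lambda^2$. Let $\Phi$ be an even Schwartz function with $\operatorname{supp}\hat\Phi\subseteq[-\Lambda,\Lambda]$ and $|\Phi(\lambda)|\lesssim(1+\lambda^2)^{-D-2}$. Then $T=\Phi(\sqrt{t\Delta})E_r$ satisfies
\[
Tu(x)=\int u(xy^{-1})k(y)\,dy,\qquad \nabla Tu(x)=\int u(xy^{-1})\nabla k(y)\,dy,
\]
where $\operatorname{supp}k\subseteq F_r$ and $\|k\|_2+\sqrt t\,\|\nabla k\|_2\lesssim\Lambda^{2D}|F_r|^{-1/2}$.
\end{prop}
\begin{proof}
Write $\nu=\nu_{\cC_r}$. The formulas hold with $k=\Phi(\sqrt{t\Delta})\nu$, which is supported in $F_r$ by finite propagation speed. Let $h(t)=\|H_t\nu\|_2$. This function is nonincreasing, and
\begin{equation}\label{eq:res}
\|(1+t\Delta)^{-D-1}\nu\|_2\leq\int_0^\infty e^{-\sigma}\sigma^Dh(\sigma t)\,d\sigma .
\end{equation}
So it suffices to show that $h(t)\lesssim(r^2/t)^D|F_r|^{-1/2}$ for $t\leq r^2$. We adapt Nash's method.

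Let $s/r$ be so small that $\cC_s\subseteq\cK_r$, and let $\beta$ be the uniform probability measure on $F_s$. We claim that, for some $D\geq n$ and all $x\in N_r^2B_r$,
\begin{equation}\label{eq:dens}
\|\nu*\delta_x*\beta\|_\infty\lesssim(r/s)^D|F_r|^{-1}.
\end{equation}
Let $x\in N_r^2b$ with $b\in B_r$, and let $\mu_j$ be the image under $\exp$ of the uniform probability measure on $j\cC_r$. The density in question is $\lesssim\psi/|bF_s|$, where $\psi(z)=\mu_4\{y:y^{-1}z\in bF_s\}$. If $\psi(z)>0$, then $z\in\exp(6\cC_r)bB_s$, because $bN_sb^{-1}\subseteq N_r$. Every $z'\in N_rbB_s$ then lies in $\exp(8\cC_r)zB_{2s}$, so that
\[
\psi(z)\lesssim\mu_{13}\{y:y^{-1}z'\in bF_s^3\}.
\]
Integration in $z'$ gives $\psi(z)|N_rbB_s|\lesssim|bF_s^3|\lesssim|bF_s|$. Since $N_rbB_{2r}\supseteq F_r$, the claim follows from \eqref{eq:doubling}.

On $F_r$, the function $H_t\nu$ is dominated by an average of measures $\nu*\delta_x$ with $x\in N_r^2B_r$. Off $F_r$ it equals $(H_t-\Phi_\Lambda(\sqrt{t\Delta}))\nu$, with $\Lambda=r/\sqrt t$. As $\|w-w*\beta\|_2\lesssim s\|\nabla w\|_2$, we deduce from \eqref{eq:dens} and \eqref{eq:trunc} that
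\[
h(t)\lesssim\frac{s}{\sqrt t}\,h(t/2)+(r/s)^{D/2}|F_r|^{-1/2}+\frac t{r^2}\|(1+t\Delta)^{-D-1}\nu\|_2 .
\]
Take $s=\eta\sqrt t$, and let $h^*=\sup_{t\leq\eta r^2}(t/r^2)^Dh(t)<\infty$. By \eqref{eq:res}, $h^*\leq C\eta h^*+C_\eta|F_r|^{-1/2}$. We conclude by choosing $\eta$ small.
\end{proof}

\section{Riesz transforms}\label{S:riesz}

Define $\omega_p(r;u)=\sup\{\|\pi(y)u-u\|_p:y\in\exp\cK_r\}$. In this section we take for granted the following estimate, which is proved in Section \ref{S:reg}.

\begin{prop}\label{prop:key}
For $2\leq p<\infty$ there is $\delta=\delta(n,p)>0$ such that
\[
\omega_p(r;H_{R^2}f)\lesssim(r/R)^{1+\delta}\|f\|_p,\qquad r>0,\ 0<R\leq1 .
\]
\end{prop}

\subsection{The gradient of the heat semigroup}

\begin{prop}\label{prop:grad}
For $2\leq p<\infty$ and $t\leq1$, $\|\nabla H_t\|_{p\to p}\lesssim t^{-1/2}$.
\end{prop}
\begin{proof}
Let $a=\sup_{t\leq1}\sqrt t\,\|\nabla H_t\|_{p\to p}<\infty$. From $v=H_tv+\int_0^tH_s\Delta v\,ds$ we get
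\begin{equation}\label{eq:interp}
\|\nabla v\|_p\leq2at^{-1/2}(\|v\|_p+t\|\Delta v\|_p),\qquad t\leq1.
\end{equation}
Given $R\leq1$ and a large $\Lambda$, put $r=R\Lambda^{-2/\delta}$ and $t=r^2/\Lambda^2$. For $\|f\|_p=1$ and $u=H_{R^2-t}f$, write
\[
H_{R^2}f=\Phi_\Lambda(\sqrt{t\Delta})E_ru+H_t(I-E_r)u+Vu,\qquad V=(H_t-\Phi_\Lambda(\sqrt{t\Delta}))E_r .
\]
By Proposition \ref{prop:kernel}, the gradient of the first term has norm $\lesssim_\Lambda1/R$. By Proposition \ref{prop:key}, that of the second has norm $\lesssim at^{-1/2}(r/R)^{1+\delta}=a/(\Lambda R)$.

The operators $V$ and $t\Delta V$ have norm $\lesssim\Lambda^{2D}$ on $L^{2p}$, by Proposition \ref{prop:kernel} and analyticity. On $L^2$ their norms decay faster than any power of $\Lambda$, by \eqref{eq:trunc}, so the same is true on $L^p$. Thus \eqref{eq:interp} gives $\|\nabla Vu\|_p\lesssim a/(\Lambda R)$. Altogether $a\leq C_\Lambda+Ca/\Lambda$, and we choose $\Lambda$ large.
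\end{proof}

By subordination, Propositions \ref{prop:key} and \ref{prop:grad} also give
\begin{equation}\label{eq:poisson}
\omega_p(r;P_sf)\lesssim(r/s)^{1+\delta}\|f\|_p,\qquad\|\nabla P_sf\|_p\lesssim s^{-1}\|f\|_p,\qquad s\leq1 .
\end{equation}

\subsection{Decomposition at a given scale}
Fix $p\in[4,\infty)$ and $u\in C_c^\infty(G)$. Put $f=\Delta^{1/2}u$ and $f^*=\sup_{t>0}|P_tf|$. Let $r_k=A^{-k}$, $k\geq1$, where $A=A(n)$ is so large that $r_1$ is small and $F_{r_{k+1}}\cdots F_{r_K}\subseteq B_{r_k}$ for all $K>k$. Let $T_r=\Phi(r\sqrt\Delta)E_r$, for a fixed even Schwartz function $\Phi$ with $\Phi(0)=1$ and $\operatorname{supp}\hat\Phi\subseteq[-1,1]$.

At scale $r$, we split $\nabla u$ into a local part $\nabla(I-P_r)u$, a regular part $\nabla T_ru$, and a remainder. The local part is handled by a Rellich identity, a tool used for a similar purpose in \cite{CDLY}.

\begin{lm}\label{lm:local}
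For compact $\Omega\subseteq G$ and $0<s\leq s'\leq Ar$,
\[
\int_\Omega|\nabla(P_s-P_{s'})u|^2\lesssim\int_{\Omega B_{2r}}(f^*)^2 .
\]
\end{lm}
\begin{proof}
The function $W(\cdot,t)=(P_{t+s}-P_{t+s'})u$ satisfies $W_{tt}=\Delta W$, $|W|\leq Arf^*$ and $|W_t|\leq2f^*$. Caccioppoli's inequality, including the boundary term $WW_t$ at $t=0$, yields
\[
\int_0^r\!\int_{\Omega B_r}(|\nabla W|^2+W_t^2)\lesssim r\int_{\Omega B_{2r}}(f^*)^2 .
\]
For $\zeta=(1-t/r)_+(1-\operatorname{dist}(\cdot,\Omega)/r)_+$ we have
\[
\frac d{dt}\int\zeta(|\nabla W|^2-W_t^2)=\int\zeta_t(|\nabla W|^2-W_t^2)-2\int W_t\,\nabla\zeta\cdot\nabla W,
\]
and it remains to integrate over $(0,r)$.
\end{proof}

\begin{lm}\label{lm:regular}
For small $r$ and $z\in F_r^2$ there is a function $e_z$ such that
\[
|\nabla T_ru(xz)|\lesssim\Big(\fint_{xF_r^5}|\nabla u|^2\Big)^{1/2}+e_z(x),\qquad\|e_z\|_p\lesssim r^{-1}\omega_p(Cr;u).
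\]
\end{lm}
\begin{proof}
Let $o_j(x)^2=\inf_{a\in\RR}\fint_{F_r^j}|u(xy^{-1})-a|^2\,dy$. Since $\int\nabla k=0$, Proposition \ref{prop:kernel} gives $|\nabla T_ru|\lesssim o_1/r$. Call a function of $x$ an \emph{error} if its $L^p$-norm is $\lesssim\omega_p(Cr;u)$. We use two facts.
\begin{itemize}
\item $o_j(xb)\lesssim o_{i+j}(x)$ if $b\in B_{ir}$ and $i+j\leq4$, by right invariance.
\item $o_j(xy_0)-o_j(x)$ is an error if $y_0\in N_r$ and $j\leq4$. This follows from Minkowski's inequality, since $yy_0y^{-1}\in\exp\cK_{Cr}$ for $y\in F_r^j$.
\end{itemize}
Hence, up to errors, $o_1(xz)\lesssim o_3(x)\lesssim o_4(xz')$ for every $z'\in F_r$. We take the quadratic mean in $z'$, and note that
\[
\fint_{F_r}o_4(xz')^2\,dz'\leq\fint_{F_r^4}\fint_{F_r}|u(xz'y^{-1})-u(xz')|^2\,dz'\,dy .
\]
Here $y^{-1}=by_0$ with $b\in B_{4r}$ and $y_0\in N_r$, and deleting $y_0$ changes the square root of the right-hand side by an error. Finally, integration along a geodesic from $e$ to $b$ gives $\fint_{F_r}|u(xz'b)-u(xz')|^2\,dz'\lesssim r^2\fint_{xF_r^5}|\nabla u|^2$.
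\end{proof}

\begin{lm}\label{lm:errors}
Let $\varepsilon_r(u)=r^{-1}\omega_p(Cr;u)+\|\nabla(P_r-T_r)u\|_p$. Then
\[
\sum_{k\geq1}\varepsilon_{r_k}(u)^p\lesssim\|f\|_p^p+\|u\|_p^p .
\]
\end{lm}
\begin{proof}
We claim that, for some $\delta>0$ and all $s\leq1$,
\begin{equation}\label{eq:eps}
\varepsilon_r(P_sh)\lesssim s^{-1}\min(r/s,s/r)^\delta\|h\|_p .
\end{equation}
For the first summand of $\varepsilon_r$, use \eqref{eq:poisson} and the trivial bound $2\|h\|_p/r$. For the second, Proposition \ref{prop:kernel} and $\int\nabla k=0$ give $\|\nabla T_rw\|_{2p}\lesssim\|\nabla w\|_{2p}$. So $\nabla(P_r-T_r)P_s$ has norm $\lesssim1/s$ on $L^{2p}$. On $L^2$ its norm is $\lesssim1/r$. For $s\geq r$ the latter norm is also $\lesssim r/s^2+r^{-1}(r/s)^{1+\delta}$, by \eqref{eq:poisson}, the spectral theorem and the identity
\[
P_r-T_r=(P_r-\Phi(r\sqrt\Delta))+\Phi(r\sqrt\Delta)(I-E_r).
\]
Interpolation proves \eqref{eq:eps}.

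Now $u=P_1(u+f)+4\int_0^{1/2}P_sf_s\,ds$, where $f_s=s\sqrt\Delta P_sf$. Moreover $\int_0^\infty\|f_s\|_p^p\,ds/s\lesssim\|f\|_p^p$, by interpolation between $p=2$ and $p=\infty$. The lemma follows from \eqref{eq:eps} and Schur's test.
\end{proof}

\subsection{A stopping time argument}

\begin{prop}\label{prop:inhom}
For $4\leq p<\infty$ and $u\in C_c^\infty(G)$, $\|\nabla u\|_p\lesssim\|\Delta^{1/2}u\|_p+\|u\|_p$.
\end{prop}
\begin{proof}
Fix $K\geq2$. Let $x_1$ be distributed according to Haar measure, and let $x_{k+1}=x_k\eta_k$ for $k\leq K$, with independent $\eta_k$ uniform on $F_{r_k}$. We write $\mathbf P$ and $\mathbf E$ for the resulting $\sigma$-finite measure and its integral. Each $x_k$ is Haar distributed and independent of the $\eta_j$. The last point $x=x_{K+1}$ equals $x_kz_k$, where $z_k=\eta_k\cdots\eta_K$ lies in $F_{r_k}^2$ and has density at most $1/|F_{r_k}|$.

For $h\geq0$ let $\mathcal M_kh=\fint_{x_kF^5_{r_k}}h$. We claim that
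\begin{equation}\label{eq:max}
\mathbf E\max_k(\mathcal M_kh)^q\lesssim\|h\|_q^q,\qquad 2\leq q<\infty .
\end{equation}
Fix the $\eta_j$. Then $\mathcal M_kh\lesssim U_kh(x)$, where $U_k=\pi(z_k^{-1})\pi(\phi_{r_k}^2)$. We have $\|(U_k-I)h\|_2\lesssim r_k\|\sqrt\Delta h\|_2$. Also $\|U_k\sqrt\Delta\|_{2\to2}\lesssim1/r_k$, because $\|\nabla\phi_{r_k}^2\|_1\lesssim1/r_k$. By the spectral theorem, $\sum_k\|(U_k-H_{r_k^2})h\|_2^2\lesssim\|h\|_2^2$. The maximal theorem for $H_t$ gives the case $q=2$, and we interpolate with $q=\infty$.

Put $v_k=\nabla P_{r_k}u(x)$, $M_k^2=\mathcal M_k(|\nabla u|^2)$, $M^*=\max_kM_k$ and $L^2=\max_k\mathcal M_k((f^*)^2)$. By Lemmas \ref{lm:regular} and \ref{lm:errors}, together with \eqref{eq:poisson} for $v_1$, there is $e^*\geq0$ with
\[
|v_1|\leq e^*,\qquad|v_k|\leq C_0M_k+e^*,\qquad\mathbf E(e^*)^p\lesssim\|f\|_p^p+\|u\|_p^p .
\]
By Lemma \ref{lm:local}, for $k\geq2$,
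\[
\mathbf E\big[\,|v_K-v_{k-1}|^2\bigm|x_1,\dots,x_k\big]\lesssim\mathcal M_k((f^*)^2).
\]
Given $\lambda>0$, let $\tau$ be the first $k\geq2$ with $M_k>\lambda$, and let $w=(|v_K|-e^*)_+$. If $w>(C_0+1)\lambda$, then $\tau\leq K$ and $|v_K-v_{\tau-1}|>\lambda$. Therefore
\[
\mathbf P(w>(C_0+1)\lambda)\lesssim\lambda^{-2}\,\mathbf E[L^2;M^*>\lambda].
\]
Integration against $\lambda^{p-1}\,d\lambda$ and \eqref{eq:max} give $\mathbf Ew^p\lesssim\|f\|_p^2\|\nabla u\|_p^{p-2}$. Thus
\[
\|\nabla P_{r_K}u\|_p\lesssim\|f\|_p+\|u\|_p+\|f\|_p^{2/p}\|\nabla u\|_p^{1-2/p}.
\]
We let $K\to\infty$, use Fatou's lemma, and absorb the last term.
\end{proof}

\section{Regularity along the distorted directions}\label{S:reg}

In this section we prove Proposition \ref{prop:key}, by interpolating between an almost Lipschitz bound on $L^p$ and a better bound on $L^2$.

\subsection{An almost Lipschitz bound on $L^p$}

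\begin{prop}\label{prop:Lp}
For $2\leq p<\infty$ and $0<\alpha<1$, $\omega_p(r;H_1f)\lesssim_\alpha r^\alpha\|f\|_p$.
\end{prop}
\begin{proof}
Let $\|f\|_p=1$ and $u=H_1f$, so that $\|\Delta u\|_p\lesssim1$. Set
\[
\Psi(Y)=\sup_{|s|\leq1}\|\pi(\exp sY)u-u\|_p,\qquad\fM=1+\sup_{r>0}r^{-\alpha}\omega_p(r;u)<\infty .
\]
By Theorem \ref{thm:geom}(i), each nonempty $S\subseteq\cK_{r_0}$ lies in a Lie body $\cC$ with
\begin{equation}\label{eq:hull}
\sup_\cC\Psi\leq\kappa\sup_S\Psi .
\end{equation}
In particular $\Psi(Y+W)\lesssim\Psi(Y)+\Psi(W)$ for $Y,W\in\cK_{r_0}$. For a stopping time $\sigma\leq t$, Dynkin's formula gives $\|u-\EE\pi(g_\sigma)u\|_p\lesssim t$, whence
\begin{equation}\label{eq:subh}
\Psi(Y)\leq\EE\,\Psi(\Ad(g_\sigma^{-1})Y)+Ct .
\end{equation}

Since $\lambda_0<1$, there is a probability measure $dm=\phi^2dx$ with $\|\nabla\phi\|_2\leq1$. It satisfies $\|\pi(g)\phi^2-\phi^2\|_1\leq2|g|$. Fix any complete flag of subspaces $0=V_0\subset\dots\subset V_n=\g$, and let
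\[
\cK_r^i(x)=\cK_r\cap\Ad(x^{-1})V_i,\qquad w_i(x,r)=\max_{\cK_r^i(x)}\Psi .
\]
We shall prove by induction on $i$ that
\begin{equation}\label{eq:ind}
\int w_i(x,r)\,dm(x)=o(\fM r^\alpha)\qquad(r\to0),
\end{equation}
uniformly in $G$, the $X_j$ and $f$. For $i=n$ this gives $\omega_p(r;u)\leq\fM r^\alpha/2$ for $r\leq r_1(n,p,\alpha)$. As $\omega_p\leq2$, it follows that $\fM\lesssim_\alpha1$.

The case $i=0$ is trivial, so assume \eqref{eq:ind} for $i-1$. Fix $j\geq1$, and put $T=2^j$ and $t=T^pr^2$. Let $J$ be a large integer, and let $r$ be small in terms of $j$ and $J$. We consider the random walk $x_l=xg_{lt}$.

\emph{Step 1: a return time.} Let $\ell$ be a linear form on $V_i$ with kernel $V_{i-1}$, and put
\[
h(x)=\max_{Y\in\cK_r^i(x)}\ell(\Ad(x)Y),\qquad\tau=\min\{l\geq1:h(x_l)\geq h(x)\}.
\]
We claim that $q(x)=\PP(\tau>J)$ satisfies a bound of Sparre Andersen type,
\begin{equation}\label{eq:SA}
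\int q\,dm\leq(2/J)^{1/2}.
\end{equation}
Extend the walk to $l<0$ by an independent copy, and give $x_0$ the Haar measure. The steps are symmetric, so this process is stationary. Let $A_k$ be the event that $h(x_l)<h(x_k)$ whenever $0<|l-k|\leq J$. The integral of $\phi^2(x_k)$ over $A_k$ equals $\int q^2\,dm$, and $A_0,\dots,A_J$ are disjoint. Hence, by Lemma \ref{lm:diff}, $(J+1)\int q^2\,dm\leq1+2\sum_{k\leq J}\EE|g_{kt}|\leq2$. This proves \eqref{eq:SA}.

\emph{Step 2: a bound for most conjugates.} Let $Y\in\cK_r^i(x)$ and $Y_l=\Ad(g_{lt}^{-1})Y$, so that $\Ad(x_l)Y_l=\Ad(x)Y$. Choose $\beta>1/2$ with $\alpha\beta<1/2$, and put
\[
\gamma=\max_{l\leq J}|g_{lt}|,\qquad\rho_0=J^\beta\sqrt t,\qquad\rho=3(j+2)\rho_0 .
\]
Suppose that $\tau\leq J$ and $\gamma\leq\rho_0$. As $h(x_\tau)\geq h(x)$, there is $Y'\in\cK_r^i(x_\tau)$ with $\ell(\Ad(x_\tau)Y')=\ell(\Ad(x_\tau)Y_\tau)$. By \eqref{eq:K}, $TY'\in\cK_{(j+1)r}$ and $T(Y_\tau-Y')\in\cK_\rho^{i-1}(x_\tau)$. Therefore
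\[
\Psi(TY_\tau)\leq\Theta+Cw_{i-1}(x_\tau,\rho),\qquad\Theta=C\fM((j+1)r)^\alpha .
\]
In the remaining cases we use \eqref{eq:K} and the definition of $\fM$. Applying \eqref{eq:subh} from time $t$ to time $\min(\tau,J)t$, we obtain $\Psi(TY_1)\leq\Theta+Z$, where
\[
Z=C\,\EE\Big[\sum_{l\leq J}w_{i-1}(x_l,\rho)+\fM\rho^\alpha\mathbf 1_{\tau>J}+\fM(j\gamma)^\alpha\mathbf 1_{\gamma>\rho_0}+Jt\Bigm|g_t\Big].
\]
Note that $Z$ does not depend on $Y$. If $x$ has law $m$, then the law of $x_l$ differs from $m$ by $o(1)$ in total variation, and $w_{i-1}(\cdot,\rho)\leq\fM\rho^\alpha$. So the inductive hypothesis, \eqref{eq:SA} and Lemma \ref{lm:diff} give
\[
\int\EE Z\,dm\leq\big(C_{j,\alpha}J^{\alpha\beta-1/2}+o(1)\big)\fM r^\alpha .
\]
Let $\mathcal G_x$ be the event that $Z\leq\Theta$ and $|g_t|\leq\rho_0$. Then $\int\PP(\mathcal G_x^c)\,dm$ is as small as we wish, if we take first $J$ large and then $r$ small.

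\emph{Step 3: a gain of $T^{-1}$.} By \eqref{eq:hull}, the set $\{W\in\cK_{r_0}:\Psi(W)\leq2\Theta\}$ lies in a Lie body $\cC$ with $\sup_\cC\Psi\lesssim\Theta$. On $\mathcal G_x$ we have $TY_1\in\cC$. Let $E=\pi(\nu_\cC)$, $y=\exp sY$ and $y_1=\exp sY_1$, where $|s|\leq1$. Then
\[
(\pi(y)-I)H_tu=(\pi(y)-I)H_t(I-E)u+\EE\,\pi(g_t)(\pi(y_1)-I)Eu .
\]
The operator $(\pi(y)-I)H_t$ has norm $\lesssim r/\sqrt t=T^{-p/2}$ on $L^2$ and at most $2$ on $L^\infty$. So the first term has $L^p$-norm $\lesssim\Theta/T$.

On $\mathcal G_x$, the operator $(\pi(y_1)-I)E$ is given by a measure on $(\exp\cC)^2$ with integral zero and total variation $\lesssim1/T$, by \eqref{eq:nu}. It thus maps $u$ to a function of norm $\lesssim\Theta/T$. Off $\mathcal G_x$ this norm is $\lesssim\Theta+\Psi(Y_1)$. Since $\|u-H_tu\|_p\lesssim t$, we conclude that
\[
w_i(x,r)\lesssim\Theta/T+t+\EE\big[\Theta+\fM(r+2|g_t|)^\alpha;\mathcal G_x^c\big].
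\]
By Lemma \ref{lm:diff}, the last term is $\lesssim_j\fM r^\alpha\PP(\mathcal G_x^c)^{1/2}$. So the upper limit of $(\fM r^\alpha)^{-1}\int w_i\,dm$ as $r\to0$ is at most $C2^{-j}(j+1)^\alpha$, uniformly in the data. As $j$ is arbitrary, \eqref{eq:ind} follows.
\end{proof}

\subsection{An improved bound on $L^2$}
The next proof is a hole-filling argument. Its model is the boundary decay that follows from a Hardy inequality; cf.\ \cite{Da}.

\begin{prop}\label{prop:L2}
There is $\delta=\delta(n)>0$ such that $\omega_2(r;H_1f)\lesssim r^{1+\delta}\|f\|_2$.
\end{prop}
\begin{proof}
Let $\|f\|_2=1$ and $u=H_1f$. With $\pi$ acting componentwise on $\nabla u$, set
\[
a(r)=r^{-1}\omega_2(r;u),\qquad b(r)=\omega_2(r;\nabla u),\qquad\vartheta(r)=\sup_{s\leq r}(a(s)+b(s)).
\]
Then $\vartheta\lesssim1$, so it suffices to find $L=L(n)$ such that, for small $r$,
\begin{equation}\label{eq:hole}
\vartheta(r)\leq\tfrac12\vartheta(Lr)+Cr .
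\end{equation}

Let $\operatorname{supp}\phi_s\subseteq B_{C_1s}$ with $C_1\geq1$, and define
\[
S(s)=\int\phi_s(y)^2\,\pi(y)^{-1}E_{C_1s}^2\,\pi(y)\,dy .
\]
Then $0\leq S(s)\leq I$, and $S(s)$ is given by a symmetric probability measure on $\exp\cK_{Cs}$. Conjugating $S(s)$ by $\pi(g)$ amounts to translating $\phi_s^2$. So $s[S(s),X_j]$ is given by a symmetric measure on $\exp\cK_{Cs}$ with integral zero and total variation $\lesssim1$. Moreover $\Ad(y^{-1})\cC_{C_1s}\supseteq\cK_s$ for $y\in\operatorname{supp}\phi_s$. By \eqref{eq:K} and \eqref{eq:nu}, for large $A$ both measures therefore change by $O(2^{-cA})$ under left or right translation by $\exp\cK_{Cs/A}$.

Fix a large integer $M$; the symbol $o(\cdot)$ refers to $A\to\infty$ with $M$ fixed. Put $s_i=A^ir$, $S_i=S(s_i)$ and $\Theta=\vartheta(s_{M+4})$, where $s_{M+4}$ is small. Call $\pi(\mu)$ \emph{negligible} if $\mu$ is supported in $(\exp\cK_{s_{M+4}})^3$, has integral zero, and $\|\mu\|\lesssim2^{-cA}$. In that case $\|\pi(\mu)u\|_2=o(r\Theta)$ and $\|\pi(\mu)\nabla u\|_2=o(\Theta)$. We also note that, for symmetric $\mu$ with integral zero,
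\begin{equation}\label{eq:sym}
\langle\pi(\mu)v,w\rangle=-\frac12\int\langle\pi(y)v-v,\pi(y)w-w\rangle\,d\mu(y).
\end{equation}

Let $D_i=S_{i-1}-S_{i+1}$. Then
\[
D_i-D_i^2=(S_{i-1}-S_{i-1}^2)+(S_{i+1}-S_{i+1}^2)+(S_{i-1}S_{i+1}+S_{i+1}S_{i-1}-2S_{i+1}).
\]
The first two brackets are nonnegative and the third is negligible. So \eqref{eq:sym} gives $\|D_i\nabla u\|_2^2\leq\langle D_i\nabla u,\nabla u\rangle+o(\Theta^2)$. Since $\sum_{i=3}^{M+2}D_i\leq2I-S_{M+2}-S_{M+3}$, there is $i\in[3,M+2]$ with $\|D_i\nabla u\|_2^2\leq2\Theta^2/M$.

For this $i$, let $\Gamma_j=[S_i,X_j]$. The operator $s_i(\Gamma_j-\Gamma_jD_i)$ is negligible, so $\|\Gamma_jD_iu\|_2\lesssim\Theta$. The operator $s_i(\Gamma_j-D_i\Gamma_jD_i)$ is negligible and symmetric. Hence, by \eqref{eq:sym},
\begin{align*}
\|(I-S_i)\nabla u\|_2^2\leq\langle(I-S_i)\nabla u,\nabla u\rangle&=\langle(I-S_i)u,\Delta u\rangle-\sum_j\langle\Gamma_ju,X_ju\rangle\\
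&\lesssim s_i\Theta+M^{-1/2}\Theta^2+o(\Theta^2).
\end{align*}
As $(\pi(y)-I)S_i$ is negligible for $y\in\exp\cK_{s_2}$, we obtain
\[
b(s_2)\lesssim(s_i\Theta)^{1/2}+M^{-1/4}\Theta+o(\Theta).
\]

Finally let $y\in\exp\cK_r$, and join $e$ to $y$ by a geodesic $\gamma$, of length $\lesssim r$. The operator $S_1(\pi(y)-I)$ is negligible, while
\[
\|(I-S_1)(\pi(y)-I)u\|_2\lesssim r\max_{g\in\gamma}\|(I-\pi(g)^{-1}S_1\pi(g))\nabla u\|_2\leq r\,b(s_2).
\]
So $a(r)\lesssim b(s_2)+o(\Theta)$. Choosing first $M$ and then $A$ large, we get $a(r)+b(r)\leq\Theta/2+Cr$. This gives \eqref{eq:hole} with $L=A^{M+4}$.
\end{proof}

\subsection{Proofs of the main results}\label{ss:proofs}

\begin{proof}[Proof of Proposition \ref{prop:key}]
Rescaling by $R\leq1$ preserves \eqref{eq:standing}, so we may take $R=1$. For $y\in\exp\cK_r$, we interpolate the bounds for $(\pi(y)-I)H_1$ given by Proposition \ref{prop:L2} on $L^2$ and by Proposition \ref{prop:Lp} on $L^{2p}$, with $\alpha$ close to $1$.
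\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By \cite[Theorem 5.1]{CJLL}, the bound $\|\nabla u\|_p\leq C_p\|(\nabla^*\nabla)^{1/2}u\|_p$ holds for $1<p\leq2$ whenever $\nabla$ is closed and densely defined, $\nabla u=0$ a.e.\ on $\{u=0\}$, and $e^{-t\nabla^*\nabla}$ is sub-Markovian. This applies here. The lower bounds in \eqref{eq:main} follow from the upper ones by duality \cite[Proposition 2.1]{CD}. By interpolation, it remains to prove the upper bound for $p\geq4$.

Suppose first that $G$ is simply connected and the $X_j$ span $\g$. As $|\nabla u|$ and $\Delta$ depend only on the associated quadratic form, we may take the $X_j$ to be a basis. Proposition \ref{prop:inhom} and rescaling give $\|\nabla u\|_p\lesssim\|\Delta^{1/2}u\|_p+\sqrt\lambda\,\|u\|_p$ for all $\lambda>\lambda_0$. Moreover $\sqrt{\lambda_0}\,\|u\|_p\lesssim\|\Delta^{1/2}u\|_p$, because $\|P_t\|_{p\to p}\leq e^{-2t\sqrt{\lambda_0}/p}$. This proves the bound.

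If $G$ is not simply connected, consider $\nabla(\varepsilon+\Delta)^{-1/2}H_\varepsilon$ on the universal cover. It is a convolution with a finite measure, and has norm $\lesssim1$ on $L^p$. The covering group is abelian, so the same bound holds on $G$, as one sees by lifting a function to F\o lner families of fundamental domains. We let $\varepsilon\to0$.

If the $X_j$ do not span $\g$, we adjoin $\varepsilon$ times a basis of $\g$. As $\varepsilon\to0$, the heat semigroups converge strongly on $L^2$, hence on $L^p$. The formula $\Delta^{1/2}u=c\int_0^\infty(u-H_tu)\,t^{-3/2}\,dt$ then allows us to pass to the limit.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:hom}]
Again we need only the upper bound for $p>2$. Write the manifold as $G/K$, where $G$ is the connected isometry group; thus $K$ is compact and $\dim G\leq n(n+1)/2$. Let the $X_j$ be an orthonormal basis of an $\Ad(K)$-invariant complement of the Lie algebra of $K$. The Riemannian measure lifts to a left Haar measure $\chi\,dx$, where $\chi$ is a character, and the Laplacian lifts to $\Delta-\sum c_jX_j$ with $c=\nabla\chi(e)$.

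If $c=0$, we apply Theorem \ref{thm:main}. Otherwise we rescale so that $|c|=1$. Conjugation by $\chi^{1/p}$ turns the gradient into $\nabla-c/p$, and the Laplacian into
\[
\mathcal L=\Delta+(2/p-1)\sum c_jX_j+1/(pp'),
\]
acting on $L^p(dx)$. Here $\|e^{-t\mathcal L}\|_{p\to p}\leq e^{-t/(pp')}$, and Theorem \ref{thm:main} gives $\|\nabla H_t\|_{p\to p}\lesssim t^{-1/2}$. By Duhamel's formula and Gronwall's inequality, $\|\nabla(e^{-t\mathcal L}-H_t)\|_{p\to p}\lesssim1$ for $t\leq1$. So $\mathcal L^{-1/2}$ and $\nabla(\mathcal L^{-1/2}-(1+\Delta)^{-1/2})$ have norm $\lesssim1$, and Theorem \ref{thm:main} bounds $\nabla(1+\Delta)^{-1/2}$.
\end{proof}

\section{Appendix: the geometry of balls}\label{S:app}

Here we prove Theorem \ref{thm:geom}, using nothing that comes after its statement.

\subsection{Construction of Lie bodies}
Every bounded subset $S$ of a finite-dimensional real vector space has a \emph{frame}, that is, a basis $v_1,\dots,v_d\in S$ of its span with $S\subseteq\sum[-2,2]v_i$. It suffices to nearly maximise the determinant. We also use two classical theorems.

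\emph{Shirshov's height theorem} (see \cite{DF}). There is $h=h(n)$ with the following property. Every word in at most $n^2$ matrices of size at most $n$, over a commutative ring, is a linear combination of products $w_1^{k_1}\cdots w_h^{k_h}$, where the $w_i$ are words of length less than $2n$. The combination has integer coefficients and does not depend on the matrices. Note that if all $k_i<n$, such a product has length at most $h_0=2n^2h$.

\emph{Browder's theorem} \cite{Br}. If $f_t$, $t\in[0,1]$, is a continuous family of self-maps of a cube, then $\{(t,\sigma):f_t(\sigma)=\sigma\}$ has a connected subset meeting both $t=0$ and $t=1$.

The next lemma is a quantitative relative of Yamabe's theorem on arcwise connected subgroups. The use of Brouwer's theorem follows Goto \cite{Go}.

\begin{lm}\label{lm:body}
There are $M,m\in\NN$ and $\varepsilon_0>0$, depending only on $n$, with the following property. Let $0\in S\subseteq\g$ be bounded, symmetric and path-connected, and $Q=\exp S$. Assume that the spectral radius of $\ad Y$ is at most $\varepsilon_0$ for $Y\in S$, and that of $\Ad(g)$ is at most $2$ for $g\in Q^m$. Then the closed convex hull $\cC$ of $S'=\Ad(Q^M)S$ is a Lie body, and $\exp\cC\subseteq Q^m$.
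\end{lm}
\begin{proof}
We choose $M$ first, as a multiple of $h_0$, and then $m$ large and $\varepsilon_0=1/(10M)$. Apply the theorems of Shirshov and Cayley--Hamilton to a frame of $\Ad(Q^{M/h_0})$. They show that $\Ad(Q^{4M})$ lies in $C$ times the symmetric convex hull of $\Ad(Q^M)$, with $C$ independent of $M$.

For $Y\in S'$ we have $\exp(MY)\in Q^{3M}$, so $T=e^{M\ad Y}$ maps $\cC$ into $C\cC$. By Hermite interpolation, $M\ad Y=\log T$ is a polynomial in $T$ of degree less than $n$ with bounded coefficients. Thus $[\cC,\cC]\subseteq(C'/M)\cC$, and $\cC$ is a Lie body if $M$ is large.

Let $v_1,\dots,v_d$ be a frame of $S'$, and let $c_i:[0,1]\to S'$ be a path from $0$ to $v_i$. The map
\[
\Pi(\sigma)=\prod_i\exp(\lfloor\sigma_i\rfloor v_i)\exp c_i(\sigma_i-\lfloor\sigma_i\rfloor)
\]
is continuous on the cube $|\sigma|_\infty\leq3d+4$, with values in $Q^m$. In the coordinates of the frame, $|\log\Pi(\sigma)-\sigma|_\infty\leq3d+2$ and $\cC\subseteq[-2,2]^d$. So, for $v\in\cC$, the map $\sigma\mapsto\sigma-\log\Pi(\sigma)+v$ has a fixed point, and $\exp v\in Q^m$.
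\end{proof}

\subsection{Passage to an ultraproduct}
Suppose that Theorem \ref{thm:geom} fails. Then for each $k$ it fails with $\kappa=k$, for some group and some $r\leq1/k$. We rescale so that $r=1$ and $\lambda_0<k^{-2}$, and take an ultraproduct, as in \cite{BGT}. By \L o\'s's theorem, it suffices to prove (i) and (ii) in the ultraproduct for $r=1$ and some standard $\kappa$.

From now on $G$ and $\g$ denote the ultraproducts, and all paths are internal. Let $\FF$ be the field of hyperreals and $O$ the ring of finite ones. We write $\approx$ for infinitesimal closeness and $\operatorname{st}$ for the standard part. Put $\Gamma=\bigcup_{j\in\NN}B_j$. Since $\lambda_0\approx0$, there is $\phi$ with $\|\phi\|_2=1$ and $\|\nabla\phi\|_2\approx0$. The Loeb measure of $\phi^2dx$ is then a probability measure on $G$ that is invariant under right translations by $\Gamma$.

\begin{lm}\label{lm:phi}
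There are a group $\mathbb K=\prod_{i=1}^q(\RR\times\mathrm O(n_i))$, with $\sum n_i=n$, and a map $\varphi=(a_i,k_i)_i:\Gamma\to{}^*\mathbb K$, internal and continuous on each $B_j$, such that:
\begin{itemize}
\item $\varphi(e)=1$ and $\varphi(gh)\approx\varphi(g)\varphi(h)$;
\item the eigenvalues of $\Ad(g)$ are those of the matrices $e^{a_i(g)}k_i(g)$, up to factors $\approx1$.
\end{itemize}
\end{lm}
\begin{proof}
For $1\leq L\in\FF$, let $O_L=\bigcup_{j\in\NN}[-e^{jL},e^{jL}]$. This is a valuation ring, with maximal ideal $\fm_L$ and real closed residue field $\FF_L$. If $L$ is finite, then $\FF_L=\RR$. Otherwise $\FF_L$ carries the nonarchimedean absolute value $|t|_L=\exp\operatorname{st}(L^{-1}\log|t|)$.

Let $\rho:\Gamma\to\mathrm{GL}_d(O_L)$ be internal and continuous on each $B_j$, with $\rho(e)=I$. We call $\rho$ \emph{admissible at level $L$} if its reduction $\bar\rho$ modulo $\fm_L$ is a homomorphism, and there is a measurable map $\xi$ from $G$ to the complete flags of $\FF_L^d$ with $\xi(xg^{-1})=\bar\rho(g)\xi(x)$. Measurable means that $G$ is a countable union of Loeb measurable sets, on each of which $\xi$ is given by the columns of an internal Borel map into $\mathrm O_d(\FF)$.

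The map $\Ad$ is admissible for $L$ large, with $\xi(x)$ the reduction of $\Ad(x^{-1})\xi_0$ for a fixed flag $\xi_0$. Admissibility is preserved by the following operations:
\begin{itemize}
\item conjugation by $\mathrm{GL}_d(O_L)$, and division by $|\det\rho|^{1/d}$;
\item passing to a level $L'$ with $O_{L'}\subseteq O_L$, if $\rho(\Gamma)\subseteq\mathrm{GL}_d(O_{L'})$;
\item passing to the diagonal blocks, if $\bar\rho$ is block triangular.
\end{itemize}
In the last case one uses the flags induced on the subspace and on the quotient. They are measurable, since Gaussian elimination gives them by fixed formulas once we prescribe which minors lie in $\fm_L$. The eigenvalues of the blocks are those of $\rho$ up to factors $\approx1$, because the characteristic polynomials agree modulo $\fm_L$ and their roots are units.

We prove the assertion for all admissible $\rho$ in place of $\Ad$, by induction on $d$. As $\log|\det\rho|$ is additive up to infinitesimals, we may assume that $|\det\rho|=1$.

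Let $L'\geq1$ be minimal such that all spectral radii on $\rho(B_{2n})$ are at most $e^{L'}$, and let $R=O_{L'}/\fm_L$. By the theorems of Shirshov and Cayley--Hamilton, applied to a frame of $\rho(B_1)$, the $R$-module generated by $\bar\rho(\Gamma)R^d$ is finitely generated. It is therefore free of rank $d$, as $R$ is a valuation ring. After a conjugation we may thus assume that $L=L'$.

If $L$ is finite and $\bar\rho(\Gamma)$ is bounded, we conjugate it into $\mathrm O(d)$, and take for $\varphi$ the orthogonal factor in the polar decomposition of $\rho$. In the other cases we show that $\bar\rho$ is reducible, so that the induction applies.

The line of the flag $\xi$ defines a $\bar\rho(\Gamma)$-invariant probability measure on projective space. We claim that it charges a proper subspace. If $L$ is finite and $\bar\rho(\Gamma)$ is unbounded, this is Furstenberg's lemma \cite{Fu}: a probability measure invariant under an unbounded subgroup of $\mathrm{PGL}_d(\RR)$ is carried by two proper subspaces. If $L$ is infinite, some $T=\bar\rho(g)$ has eigenvalues of different absolute values. Split $\FF_L^d=V'\oplus V''$, where $V'$ corresponds to the largest one. For $v=v'+v''$ with $v',v''\neq0$ we have $\|T^jv'\|_L/\|T^jv''\|_L\to\infty$. By Poincar\'e recurrence, the measure is carried by $V'\cup V''$.

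Among the charged subspaces of least dimension, those of greatest measure form a finite invariant set $\{W_1,\dots,W_l\}$. Lift them to $\FF^d$, where their mutual distances exceed $e^{-jL}$ for some $j\in\NN$. For $g\in B_1$, the subspace $\rho(g)W_1$ lies within $e^{-(j+1)L}$ of one of them. By continuity along geodesics, it is always the first. So $W_1$ is invariant under $\bar\rho$.
\end{proof}

We give $\mathbb K$ a bi-invariant Riemannian metric, and write $|\cdot|$ for the distance from $1$.

\begin{proof}[Proof of Theorem \ref{thm:geom}(i)]
The set $\Gamma_0=\{g\in\Gamma:\varphi(g)\approx1\}$ is a group. It contains every $g\in\Gamma$ with $\Ad(g)$ unipotent, by Lemma \ref{lm:phi}. So Lemma \ref{lm:body} applies to $\cU_j$ for standard $j$, and gives $\exp\cK_j\subseteq\Gamma_0\cap B_{2mj}$.

For $Y\in\cK_j$, the eigenvalues of $e^{t\ad Y}$ are therefore $\approx1$ for all $t\in[0,1]$, so those of $\ad Y$ are infinitesimal. Thus Lemma \ref{lm:body} applies to every nonempty internal $S=[-1,1]S\subseteq\cK_j$. By \eqref{eq:K}, the resulting body lies in $\cK_{(1+4mM)j}$.
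\end{proof}

It follows from this and \eqref{eq:K} that $\mathfrak K=\bigcup_{j\in\NN}\cK_j$ is an $\Ad(\Gamma)$-invariant $O$-module, and that $\cN=\exp\mathfrak K$ is a normal subgroup of $\Gamma$.

\subsection{The covering property}

\begin{proof}[Proof of Theorem \ref{thm:geom}(ii)]
We shall find a countable set $\Xi$ with $\Gamma\subseteq\Xi B_1\cN$. By saturation, $B_2$ is then covered by finitely many sets $xB_1\exp\cK_j$ with $j$ standard, and (ii) follows by inversion.

Let $\bar\varphi$ be the standard part of the compact component of $\varphi$; it is a homomorphism. For standard $s>0$ the sets $\bar\varphi(B_s)$ are compact and connected, so their intersection $K_0$ is a compact connected group. Put $K_1=[K_0,K_0]$ and $\mathbb A=\RR^q\times K_0/K_1$.

We choose a large $C_*=C_*(n)$, then a sufficiently small standard $\varepsilon>0$, and then a sufficiently small standard $s>0$. In particular, $\varphi(B_{C_*s})$ lies within $\varepsilon$ of $\RR^q\times K_0$. Composing $\varphi$ with the nearest point projection and the quotient map gives a continuous map $\psi:B_{C_*s}\to{}^*\mathbb A$, which is multiplicative up to $4\varepsilon$.

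Let $Q$ be the set of endpoints of the paths that start at $e$ and stay in
\[
\{g\in B_{2C_*s}:|\varphi(g)|\leq2C_*\varepsilon\},
\]
and let $\Gamma_1$ be the normal subgroup of $\Gamma$ generated by $Q$.

\emph{Step 1: if a path $y_t$ from $e$ stays in $\{g\in B_{C_*s}:|\psi(g)|\leq C_*\varepsilon\}$, then $y_1\in\Gamma_1$.}

Given $a,b\in K_0$ and a standard $\delta>0$, pick $g,h\in B_\delta$ with $\bar\varphi(g)=a$ and $\bar\varphi(h)=b$. As $h$ moves to $e$ along a geodesic, $[g,h]$ traces a path in $B_{4\delta}$ on which $|\varphi|$ is at most $2|a|$ plus an infinitesimal. Products of $\dim K_1$ commutators $[a,b]$, with $a$ in any given neighbourhood of $1$, cover a neighbourhood of $1$ in $K_1$, since the ranges of the maps $\Ad(a)-I$ span its Lie algebra. So there is a neighbourhood $U$ of $1$ in $K_1$ with the following property: each point of $U$ is $\approx\varphi(c)$, where $c$ is joined to $e$ by a path on which $|\varphi|\leq\varepsilon$, inside an arbitrarily small standard ball.

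Every path in $K_1$ from $1$ is a uniform limit of paths $\exp V_t$, where $V_t$ is continuous, $V_0=0$, and $V_t$ stays in a fixed ball of the Lie algebra. To see this, lift to the universal cover, push the path off the singular set, which has codimension at least $3$, and take logarithms conjugate to points of the fundamental alcove \cite[Chapter V]{BtD}. By transfer, $\varphi(y_t)$ stays within $(C_*+2)\varepsilon$ of such a path $\exp V_t$.

Take a finite $\varepsilon$-net of that ball containing $0$, and $l\in\NN$ such that $\exp(V/l)\in U$ for all $V$ in the net. For these $V$, choose $c_V$ as above, with its path in $B_{s/l}$, such that $\varphi(c_V)\approx\exp(V/l)$ and $c_0=e$. If $|V-V'|\leq3\varepsilon$, we join $c_V^l$ to $c_{V'}^l$ by changing one factor at a time, passing through $e$. Along this path $\varphi$ stays within $6\varepsilon$ of $\exp V$.

By concatenation we obtain a path $z_t$ in $B_s$ from $e$, such that $z_1\in Q^l$ and $\varphi(z_t)$ stays within $10\varepsilon$ of $\exp V_t$. The path $y_tz_t^{-1}$ shows that $y_1z_1^{-1}\in Q$. So $y_1\in\Gamma_1$.

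\emph{Step 2: $\Gamma\subseteq\Xi_1\Gamma_1B_{1/2}$ for a countable set $\Xi_1$.}

Step 1 applies to commutators of elements of $B_s$, so $\Gamma/\Gamma_1$ is abelian. Let $d=\dim\mathbb A$. For a geodesic $\gamma$ from $e$ of length at most $s$, let $w_\gamma(t)\in\FF^d$ be the lift of $\psi(\gamma(t))$ starting at $0$. Take a frame $v_1,\dots,v_d$ of the union of the set of all points $w_\gamma(t)$ and the ball of radius $\varepsilon$.

If $v_i=w_\gamma(1)$ for some $\gamma$, put $\gamma_i=\gamma$ and $c_i=w_\gamma$. Otherwise put $\gamma_i\equiv e$ and $c_i(t)=tv_i$. Extend these paths to the whole line by $\gamma_i(1+t)=\gamma_i(1)\gamma_i(t)$ and $c_i(1+t)=v_i+c_i(t)$. On the cube $|\sigma|_\infty\leq3d+2$, set
\[
\Pi(\sigma)=\prod_i\gamma_i(\sigma_i),\qquad c(\sigma)=\sum_ic_i(\sigma_i).
\]
Then $\psi(\Pi(\sigma))$ lies within $C\varepsilon$ of the image of $c(\sigma)$. In the coordinates of the frame, $|c(\sigma)-\sigma|_\infty\leq3d$.

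Given any $\gamma$ as above, apply Browder's theorem to $f_t(\sigma)=\sigma-c(\sigma)+w_\gamma(t)$. It yields a connected set, containing points $(0,\sigma')$ and $(1,\sigma'')$, on which $|\psi(\gamma(t)\Pi(\sigma)^{-1})|<C\varepsilon$. This inequality persists on a path-connected neighbourhood of the set. By Step 1, $\Pi(\sigma')\gamma(1)\Pi(\sigma'')^{-1}\in\Gamma_1$.

Thus, modulo $\Gamma_1$, each element of $\Gamma$ is a finite product of elements $\gamma_i(t)^{\pm1}$ with $0\leq t\leq1$. As $\Gamma/\Gamma_1$ is abelian, replacing each $t$ by a close standard rational changes the product by an element of $\Gamma_1B_{1/2}$. So we may take for $\Xi_1$ the group generated by the $\gamma_i(t)$, $t\in\mathbb Q$.

\emph{Step 3: $\Gamma_1\subseteq\Xi_2B_{1/2}\cN$ for a countable set $\Xi_2$.}

Along the paths defining $Q$, the eigenvalues of $\Ad$ are close to $1$. By the first paragraph of Section \ref{ss:dist}, these paths lift through $\exp$ to paths from $0$, along which $\ad$ is the logarithm of $\Ad$. The endpoints of the lifts and their negatives form a symmetric, path-connected, internally bounded set $S$.

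For standard $j>0$ we have $|\varphi|\leq3C_*\varepsilon$ on $\exp\Ad(B_j)S$. So Lemma \ref{lm:body} provides Lie bodies $\cD_j\supseteq\Ad(B_j)S$ with $\exp\cD_j\subseteq B_{2m(j+C_*s)}$. In particular $\exp\cD_s\subseteq B_{1/2}$. Let $\mathfrak A$ be the $O$-module generated by $\Ad(\Gamma)S$. Each finite subset of $\mathfrak A$ lies in some $j\cD_j$.

Let $g\in\Gamma$ and $T=\Ad(g)$. Factor the characteristic polynomial of $T$ as $\chi_0\chi_1$, where both factors are monic, $\chi_0$ has finite roots and $\chi_1$ has infinite roots. Then $\chi_0$ has coefficients in $O$. We claim that
\begin{equation}\label{eq:integral}
\chi_0(T)\mathfrak A\subseteq\mathfrak K .
\end{equation}
Indeed, any $Y\in\chi_0(T)\mathfrak A$ is annihilated by a monic polynomial in $T^{-1}$, of degree at most $n$, with infinitesimal lower coefficients. So the symmetric convex hull $\mathcal E$ of $\{T^{-i}Y:0\leq i<n\}$ satisfies $T^{-n}\mathcal E\subseteq\frac12\mathcal E$. Hence $0$ is in the closure of the adjoint orbit of $Y$, and $\ad Y$ is nilpotent. Moreover $\exp\mathcal E\subseteq B_j$ for some standard $j$. For every hyperinteger $l\geq0$ and $|t|\leq2^l$,
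\[
|\exp tY|=|g^{nl}\exp(tT^{-nl}Y)g^{-nl}|\leq2nl|g|+j .
\]
So $Y\in\cU_{j'}$ for a standard $j'$, and \eqref{eq:integral} is proved.

Thus each $\Ad(g)$, acting on $\mathfrak A/(\mathfrak A\cap\mathfrak K)$, satisfies a monic equation over $O$ of degree at most $n$. Shirshov's theorem, applied to a frame of $\Ad(B_{s/h_0})$, shows that this module is generated by $\Ad(B_s)S$. In other words, $\mathfrak A\subseteq O\cD_s+\mathfrak K$.

Let $Y\in O\cD_s$ and $W\in\mathfrak K$. The path $\exp(-tY)\exp t(Y+W)$, $0\leq t\leq1$, has right logarithmic derivative $\Ad(\exp(-tY))W$. This stays in some $\cK_j$, hence in a Lie body $\cC\subseteq\mathfrak K$, so the path ends in $\exp2\cC\subseteq\cN$. Consequently $\Gamma_1\subseteq\bigcup_{j\in\NN}(\exp\cD_s)^j\cN$. Each $(\exp\cD_s)^j$ is covered by finitely many left translates of $\exp\cD_s\subseteq B_{1/2}$, and Step 3 follows.

As $\cN$ is normal, Steps 2 and 3 give $\Gamma\subseteq\Xi_1\Xi_2B_1\cN$, as required.
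\end{proof}

\end{document}
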